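\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\M{{\mathcal{M}}}
\def\Mb{{\overline{\mathcal{M}}}}
\def\P{{\mathbb{P}}}
\def\E{{\mathbb{E}}}
\def\vol{\operatorname{vol}}
\def\tr{\operatorname{tr}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}

\begin{document}

\title{Canonical volume of $\M_g$ and hyperbolic systole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 Mathematics Subject Classification 14H10, 32G15, 32L10, 14E05.}


\begin{abstract}
We determine the large genus asymptotics of the canonical volume of the
moduli space of curves, the birational invariant which measures the growth
of its plurigenera. More generally, we prove that the volume of the class
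$\kappa-t\delta$, divided by that of $\kappa$, converges for every $t>0$ to
the limiting probability that a Weil-Petersson random hyperbolic surface has
systole at least $2\pi\sqrt t$. In each fixed genus the corresponding
probability is an upper bound. We also show that these volumes are asymptotic
to top self-intersection numbers, even far outside the nef cone, and that the
sections of these classes become uniformly distributed over the thick part of
moduli space.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $\Mb_g$ be the moduli space of stable complex curves of genus $g\geq4$,
regarded as an orbifold of dimension $n=3g-3$. Let $\lambda$ be the Hodge
class, let $\delta_0,\ldots,\delta_{\lfloor g/2\rfloor}$ be the boundary
classes, with sum $\delta$, and let $\kappa=12\lambda-\delta$, which is ample.
The volume of a $\mathbb{Q}$-divisor class $D$ is
\[
\vol(D)=\lim_{k\to\infty}\frac{n!}{k^n}\,h^0(\Mb_g,kD),
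\]
where $k$ is sufficiently divisible. The \emph{canonical volume} $\vol(\M_g)$
is the volume of the canonical class of any smooth projective variety
birational to the coarse moduli space. Thus the $m$-th plurigenus of $\M_g$
grows like $\vol(\M_g)\,m^n/n!$.

Harris and Mumford \cite{HM}, and Eisenbud and Harris \cite{EH}, proved that
$\vol(\M_g)>0$ for $g\geq24$. The size of this invariant has remained unknown.
By \cite{HM} it is the volume of
\begin{equation}\label{e:K}
K=13\lambda-2\delta-\delta_1
=\tfrac{13}{12}\big(\kappa-\tfrac{11}{13}\delta-\tfrac{12}{13}\delta_1\big).
\end{equation}
This class is not nef, and no explicit minimal model is known on which its
volume could be computed as an intersection number. The best estimate that we
know of comes from the recent theorem of Bakker and Grushevsky \cite{BG}, that
the slope of $\Mb_g$ has order $(\log g)^{-2}$. It implies
\begin{equation}\label{e:known}
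\exp\big(-Cg/(\log g)^2\big)\leq
\frac{\vol(\M_g)}{(13/12)^n\,\kappa^n}\leq1 .
\end{equation}

We will show that the ratio in \eqref{e:known} has a positive limit, and
compute it. This is a special case of our main theorem. Put
\[
\Lambda(L)=\int_0^L\frac{\cosh x-1}{x}\,dx .
\]

\begin{theorem}\label{t:main}
Fix rational numbers $0<t\leq T$. Let $D=\kappa-\sum_i t_i\delta_i$, where the
$t_i$ are rational, $t_0=t$ and $0\leq t_i\leq T$. Then, uniformly in the
$t_i$,
\[
\lim_{g\to\infty}\frac{\vol(D)}{\kappa^n}
=\lim_{g\to\infty}\frac{D^n}{\kappa^n}
=\exp\big(-\Lambda(2\pi\sqrt t\,)\big).
\]
\end{theorem}

The right hand side has a meaning in hyperbolic geometry. Let $\P$ be the
Weil-Petersson probability measure on $\M_g$. Mirzakhani and Petri \cite{MP}
showed that $e^{-\Lambda(L)}$ is the limit of the probability that the systole
of $X\in\M_g$ is at least $L$. One half of this relation between volumes and
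systoles holds without passing to a limit. We say that a simple closed
geodesic $\gamma$ has \emph{type} $i$ if pinching it leads to $\delta_i$, so
that type $0$ means nonseparating. Writing $\ell_\gamma$ for its length, we set
\[
\mathcal{S}_D=\big\{X\in\M_g\ \big|\ \ell_\gamma(X)\geq2\pi\sqrt{t_i}
\ \text{ for all $i$ and all $\gamma$ of type $i$}\big\}.
\]

\begin{theorem}\label{t:upper}
For every $g\geq4$ and all rational $t_i\geq0$, the class
$D=\kappa-\sum_it_i\delta_i$ satisfies
\[
\vol(D)\leq\kappa^n\,\P(\mathcal{S}_D).
\]
\end{theorem}

Let $V_g=(2\pi^2)^n\kappa^n/n!$ be the Weil-Petersson volume of $\M_g$, whose
asymptotics were found by Mirzakhani and Zograf \cite{MZ} (see \eqref{e:MZ}
below). Theorem \ref{t:main}, applied to \eqref{e:K}, gives

\begin{corollary}\label{c:canonical}
As $g\to\infty$,
\[
\vol(\M_g)\ \sim\ K^{3g-3}\ \sim\
e^{-\Lambda_*}\Big(\frac{13}{24\pi^2}\Big)^{3g-3}(3g-3)!\,V_g,
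\]
where $\Lambda_*=\Lambda\big(2\pi\sqrt{11/13}\,\big)=33.89\ldots$.
\end{corollary}

In other words, the ratio in \eqref{e:known} tends to the limiting proportion
of surfaces with no closed geodesic shorter than $2\pi\sqrt{11/13}=5.779\ldots$.

Our second corollary says that the sections of $kD$ are in fact located on
$\mathcal{S}_D$. We view them as sections of $k\kappa$ which vanish along the
boundary, and measure them with the Weil-Petersson metric on $\kappa$ and a
smooth volume form $dV$ on $\Mb_g$. For an orthonormal basis $\{F_j\}$ of
$H^0(kD)$, let
\[
B_k=\sum_j\|F_j\|^2,\qquad \nu_k=\frac{n!}{k^n\kappa^n}\,B_k\,dV .
\]

\begin{corollary}\label{c:bergman}
In the setting of Theorem \ref{t:main}, suppose that all $t_i>0$. Then, in the
total variation norm,
\[
\lim_{g\to\infty}\ \lim_{k\to\infty}\
\big\|\,\nu_k-\P|_{\mathcal{S}_D}\big\|=0 .
\]
\end{corollary}

The closest earlier work is \cite{BG}. There, volumes are estimated from below
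by restricting sections repeatedly to the boundary and using Mirzakhani's
bounds for Weil-Petersson volumes. It is shown in this way that vanishing along
the separating boundary costs only $o(\kappa^n)$, and that $\kappa-t\delta$ is
big for large $g$. Our lower bound is obtained differently. We write down a
metric on $D$ in terms of short geodesics, whose curvature is positive outside
a set of small measure, and we apply Demailly's holomorphic Morse inequalities.
Modifications of the Weil-Petersson potential by functions of short lengths go
back to Wolpert \cite{W90} and McMullen \cite{Mc00}. For the upper bound we
restrict sections to plumbing discs, an idea which is used in \cite{BG} to bound
the slope from below. The exact constant comes from plumbing along a geodesic,
where the formula of Zograf and Takhtajan \cite{ZT} for the variation of the
Fuchsian projective connection can be integrated explicitly.

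We keep $t$ fixed throughout, and we do not estimate the rate of convergence.
Our results concern the growth of the plurigenera, and give no information
about any single one of them.

Section \ref{s:background} lists the results that we quote. Sections
\ref{s:disc} and \ref{s:upper} contain the proof of Theorem \ref{t:upper}.
In Sections \ref{s:variation} and \ref{s:moments} we establish two estimates
which are uniform in the genus. The metric on $D$ is constructed in Section
\ref{s:metric}, and the last section completes the proofs of Theorem
\ref{t:main} and its corollaries.

\section{Preliminary background}\label{s:background}

\subsection{The Weil-Petersson metric on $\kappa$}\label{ss:WP}

We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A tangent vector to $\M_g$
at $X$ is a harmonic Beltrami differential $\mu$, with norm
$\|\mu\|^2=\int_X|\mu|^2dA$, where $dA$ is the area form of the metric of
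curvature $-1$. Let $\omega$ be the K\"ahler form whose restriction to a
holomorphic curve with parameter $\tau$ and tangent vector $\mu$ is
\begin{equation}\label{e:omega}
\omega=\frac{i}{2\pi^2}\,\|\mu\|^2\,d\tau\wedge d\bar\tau .
\end{equation}
We need two results of Wolpert \cite{W85}, \cite{W90}. First, $\kappa$ carries
a continuous Hermitian metric over $\Mb_g$, which is smooth over $\M_g$ with
curvature form $\omega$. We write it locally as $e^{-\rho}$, so that
$dd^c\rho=\omega$. In particular $\P=\omega^n/\kappa^n$. Second, let
$q_1,\ldots,q_r$ be smoothing parameters for the nodes of a stable curve. Near
that curve the pinching geodesics satisfy
\begin{equation}\label{e:pinch}
\frac1{\ell_{\gamma_j}}=-\frac{1}{4\pi^2}\log|q_j|^2+O(1),
\end{equation}
and the lengths of all other simple closed geodesics are bounded below.

\subsection{Basic facts on simple closed geodesics}\label{ss:geodesics}

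Let $\gamma\subset X$ be a simple closed geodesic of length $\ell$. The
corresponding annular cover of $X$ is
\[
A=\{z=x+iy\in\mathbb{C}/\ell\mathbb{Z}\ |\ |y|<\pi/2\},
\qquad ds=|dz|/\cos y .
\]
By the collar theorem \cite[Chapter 4]{Bu}, the \emph{standard collar}
$\{\tan|y|<1/\sinh(\ell/2)\}$ embeds in $X$, and disjoint simple closed
geodesics have disjoint standard collars.

In the coordinate $z$, the first derivative and the Weil-Petersson Hessian of
$\ell$ are
\begin{equation}\label{e:Wolf}
\begin{split}
d\ell(\mu)&=\Re\int_\gamma\mu\,dx,\\
\operatorname{Hess}\ell\,(\mu,\mu)&=\int_\gamma2(2-\Delta)^{-1}|\mu|^2\,dx
+\int_\gamma(\Im\mu)\Big(1-\frac{d^2}{dx^2}\Big)^{-1}(\Im\mu)\,dx ,
\end{split}
\end{equation}
where $\Delta\leq0$ is the Laplacian of $X$. The second formula is due to Wolf
\cite{Wo}.

Given $L>0$, we call a simple closed geodesic \emph{short} if its length is at
most $L$, and we denote by $N(X)$ the number of short geodesics. For
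$\epsilon>0$, a \emph{tube} is the neighborhood $\{|y|\leq y_1\}$ of a simple
closed geodesic of length $\ell\leq\epsilon/2$, where $\cos y_1=\ell/\epsilon$.
Its boundary circles have length $\epsilon$ and lie at distance greater than $1$
from the core. By the collar theorem we can fix $\epsilon=\epsilon(L)$ so small
that the $1$-neighborhoods of the tubes are embedded and disjoint, and meet no
short geodesic other than their cores. The complement $X_0$ of the tubes has
injectivity radius bounded below in terms of $L$.

From now on, $C$ denotes a constant which may depend on $L$, but not on $g$ or
$X$.

\subsection{Random surfaces of large genus}\label{ss:random}

Let $V_{h,m}(x_1,\ldots,x_m)$ be the Weil-Petersson volume of the moduli space
of surfaces of genus $h$ with geodesic boundary lengths $x_j$, and let
$V_{h,m}$ be its value at zero. By \cite[Lemma 3.2]{M13},
\begin{equation}\label{e:Mirz}
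V_{h,m}(x)\leq e^{(x_1+\cdots+x_m)/2}\,V_{h,m},\qquad
V_{h,m+1}\leq C(2h-2+m)V_{h,m}.
\end{equation}
By \cite{MZ}, there is a constant $c_0>0$ such that
\begin{equation}\label{e:MZ}
V_g\sim c_0\,(2g-3)!\,(4\pi^2)^{2g-3}g^{-1/2}.
\end{equation}

For $R>0$, let $\mathcal{G}=\mathcal{G}(L,R)\subset\M_g$ be the set of surfaces
on which all primitive closed geodesics of length at most $L$ are simple and
nonseparating, and have embedded, pairwise disjoint collars of radius $R$. For
fixed $L$ and $R$ we have, as $g\to\infty$,
\begin{equation}\label{e:random}
\P(\mathcal{G})\to1,\qquad
\P(\operatorname{sys}X\geq L)\to e^{-\Lambda(L)} .
\end{equation}
The first limit combines Mirzakhani's bound for separating geodesics
\cite{M13} with the tangle-free property of Monk and Thomas \cite{MT}. The
second follows from the Poisson limit theorem of \cite{MP}.

\section{Weil-Petersson potential over a plumbing disc}\label{s:disc}

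Fix $X\in\M_g$ and a simple closed geodesic $\gamma$ of length $\ell$, with an
embedded collar $\{|y|<a\}$. For $\Im\tau>-a$, let $X_\tau$ be the union of
$X\setminus\{|y|\leq a/2\}$ and the annulus
\[
A_\tau=\{z\in\mathbb{C}/\ell\mathbb{Z}\ |\ -a<\Im z<\Im\tau+a\}.
\]
The lower part of the collar is glued to $A_\tau$ by the identity, and the upper
part by $z\mapsto z+\tau$. This is the complex earthquake along $\gamma$
\cite{Mc98}. It is also the plumbing family with parameter
$q=e^{2\pi i\tau/\ell}$. Hence it extends to a holomorphic map
\[
f:\{|q|<e^{2\pi a/\ell}\}\to\Mb_g,\qquad f(1)=X,
\]
where $f(0)$ has exactly one node, with smoothing parameter $q$.

Let $e^{\phi}|dz|^2$ be the hyperbolic metric of $X_\tau$, so that
$\phi_{z\bar z}=\frac12e^\phi$. The function $S=\phi_{zz}-\frac12\phi_z^2$ is
holomorphic on $A_\tau$, and is the Schwarzian derivative of the developing map
to the hyperbolic plane. Define
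\[
b(\tau)=\oint\big(S+\tfrac12\big)\,dz ,
\]
where the integral is over any horizontal circle in $A_\tau$. This function is
smooth and has period $\ell$.

\begin{lemma}\label{l:b}
We have $b(\tau)=0$ for real $\tau$, and $b(\tau)\to\ell/2$ uniformly as
$\Im\tau\to\infty$. If $\mu$ is the harmonic Beltrami differential representing
$\partial/\partial\tau$, then $b_{\bar\tau}=i\|\mu\|^2$.
\end{lemma}

\begin{proof}
For real $\tau$ the gluing is an isometry. Hence $e^\phi=1/\cos^2y$ and
$S=-\frac12$. In general, since $A_\tau$ is embedded and essential, the
developing map is univalent on the strip which covers $A_\tau$. The Kraus-Nehari
inequality then gives $S=O((\Im\tau)^{-2})$ on the middle circle. This proves
the first two claims.

The third is a case of the formula of \cite{ZT}, and we check it directly. The
vector field $\partial_\tau-2e^{-\phi}\phi_{\tau\bar z}\,\partial_z$ is the lift
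of $\partial_\tau$ which is orthogonal to the fibers for
$i\partial\bar\partial\phi$, so it is defined on the whole family. Its
$\bar\partial$ along a fiber is
$\mu=-2(e^{-\phi}\phi_{\tau\bar z})_{\bar z}$, and
\[
Q:=e^\phi\bar\mu
=-2\big(\phi_{\bar\tau zz}-\phi_z\phi_{\bar\tau z}\big)=-2S_{\bar\tau}.
\]
Thus $Q$ is holomorphic, and $\mu$ is the harmonic representative of the
Kodaira-Spencer class. Another lift is $\partial_\tau+\chi(y)\partial_z$, where
$\chi$ equals $0$ near the lower end of $A_\tau$ and $1$ near the upper end. It
gives the representative $\frac i2\chi'(y)$. Pairing both representatives with
$Q$, we get
\[
\|\mu\|^2=\int_{A_\tau}\tfrac i2\chi'(y)\,Q\,dx\,dy
=\tfrac i2\oint Q\,dz=-i\,b_{\bar\tau}. \qedhere
\]
\end{proof}

Trivialize $f^*\kappa$, and let $w$ be the weight $\rho\circ f$ minus the
harmonic extension of its values on $|q|=1$. Then $w$ is continuous on
$|q|\leq1$, smooth for $0<|q|\leq1$, and zero on $|q|=1$. It satisfies
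$dd^cw=f^*\omega$ for $q\neq0$.

\begin{proposition}\label{p:w}
As $\Im\tau\to0^+$,
\[
w=-\frac{\ell}{\pi}\Im\tau+O\big((\Im\tau)^2\big).
\]
\end{proposition}

\begin{proof}
By \eqref{e:omega}, $w_{\tau\bar\tau}=\|\mu\|^2/\pi$. So Lemma \ref{l:b} shows
that $\Phi=w_\tau+ib/\pi$ is a holomorphic function of $q$ for $0<|q|<1$. Its
value at $\tau$ is its average against a fixed radial bump function centered at
$\tau$. In this average we integrate the term $w_\tau$ by parts. Since $w$ tends
to a constant as $\Im\tau\to\infty$, that term tends to zero. Hence $\Phi$
extends across $q=0$ with value $i\ell/2\pi$.

On $|q|=1$ both $w$ and $b$ vanish, so
$\Phi=-\frac i2\,\partial w/\partial(\Im\tau)$ is purely imaginary there.
Therefore $\Phi$ is constant, and $\partial w/\partial(\Im\tau)=-\ell/\pi$ on
$|q|=1$.
\end{proof}

\section{Proof of Theorem \ref{t:upper}}\label{s:upper}

The volume is continuous in the $t_i$, and $\mathcal{S}_D$ shrinks as they
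increase. We may therefore assume that all $t_i>0$. We may also assume that some
multiple of $D$ has a nonzero section. We use the envelope method of Berman
\cite{Be}.

Let $P\leq0$ be the upper semicontinuous regularization of
\[
\sup\big\{\tfrac1k\log\|F\|^2\ \big|\ F\in H^0(kD),\ \sup\|F\|\leq1\big\},
\]
where $k$ runs over all sufficiently divisible integers and the norm is that of
$k\kappa$. In a chart, let $i(j)$ be the type of the node with parameter $q_j$,
and write $F=F_0\prod_jq_j^{kt_{i(j)}}$. By the maximum principle, the functions
$\frac1k\log|F_0|^2$ are locally uniformly bounded above. Hence
\begin{equation}\label{e:psh}
P+\rho-\sum_jt_{i(j)}\log|q_j|^2
\end{equation}
extends to a plurisubharmonic function in each chart. In particular
$Z=\{P=0\}$ is a compact subset of $\M_g$.

\begin{proposition}\label{p:contact}
The set $Z$ is contained in $\mathcal{S}_D$.
\end{proposition}

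\begin{proof}
Suppose that $X\in Z$ has a geodesic of type $i$ and length
$\ell<2\pi\sqrt{t_i}$, and take $f$ and $w$ as in Section \ref{s:disc}. By
\eqref{e:psh}, the function $P\circ f+w-t_i\log|q|^2$ is subharmonic on the unit
disc. It is upper semicontinuous on the closed disc and nonpositive on the
circle, so it is nonpositive. Since $\log|q|^2=-4\pi\Im\tau/\ell$, Proposition
\ref{p:w} gives
\[
P\circ f\leq-\frac{4\pi^2t_i-\ell^2}{\pi\ell}\,\Im\tau
+O\big((\Im\tau)^2\big)\qquad\text{for}\quad\Im\tau\geq0 .
\]
For $\Im\tau<0$ we still have $P\circ f\leq0$. So for small $r$, the mean of
$P\circ f$ over $|\tau|=r$ is at most $-cr$, for some $c>0$. On the other hand,
$(P+\rho)\circ f$ is subharmonic, $\rho$ is smooth near $X$, and $P(X)=0$. Hence
this mean is at least $-O(r^2)$, which is a contradiction.
\end{proof}

The value $B_k(X)$ is the maximum of $\|F(X)\|^2$ over sections of unit $L^2$
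norm. The metric on $\kappa$ is continuous, so for each $\eta>0$ the mean value
inequality gives $\sup\|F\|^2=O(e^{\eta k})$ for such sections. Thus
$B_k=O(e^{k(P+\eta)})$, and $B_k\to0$ uniformly outside any neighborhood of $Z$.

On $\M_g$ the metric is smooth, and we can use the local holomorphic Morse
inequality \cite{Be}, which is the mean value inequality on balls of radius
$k^{-1/2}\log k$. It says that $k^{-n}B_k$ is bounded on compact subsets of
$\M_g$, and that
\[
\limsup_{k\to\infty}\ n!\,k^{-n}B_k\,dV\leq\omega^n
\]
at every curve without automorphisms.

It follows that the densities of the $\nu_k$ are uniformly bounded on $\Mb_g$,
and that their upper limit is almost everywhere at most the density of $\P|_Z$.
By Proposition \ref{p:contact} and dominated convergence,
\begin{equation}\label{e:positive-part}
\big(\nu_k-\P|_{\mathcal{S}_D}\big)^+(\Mb_g)\to0
\qquad\text{as}\quad k\to\infty .
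\end{equation}
The total mass of $\nu_k$ tends to $\vol(D)/\kappa^n$, so this proves Theorem
\ref{t:upper}.

\section{Variation of the function $1/\ell$}\label{s:variation}

Let $\gamma$ be a short geodesic of length $\ell$, and put $u=1/\ell$. On the
annular cover $A$, a harmonic Beltrami differential has an expansion
\[
\mu=\cos^2y\,\sum_{j\in\mathbb{Z}}a_j\,e^{-2\pi ij\bar z/\ell}
=a_0\cos^2y+\mu' .
\]
The terms are orthogonal on each horizontal circle. By \eqref{e:Wolf},
$\partial\ell(\mu)=\ell a_0/2$.

\subsection{First variation}

\begin{lemma}\label{l:first}
Suppose that the collar $\mathcal{C}=\{|y|<y_0\}$ embeds in $X$, and let
$\theta=\frac2\pi\int_{-y_0}^{y_0}\cos^2y\,dy$. Then
\[
2\pi\ell^3\,|\partial u(\mu)|^2\leq\theta^{-1}\int_{\mathcal{C}}|\mu|^2dA .
\]
\end{lemma}

\begin{proof}
The left hand side equals $\frac\pi2\ell|a_0|^2$. The term $a_0\cos^2y$
contributes $\frac\pi2\theta\ell|a_0|^2$ to the integral.
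\end{proof}

Note that $\theta\to1$ as the radius of the collar tends to infinity. For the
standard collar of a short geodesic, $\theta^{-1}\leq C$.

\subsection{Second variation}

The sign in the next proposition is known from Wolpert's work \cite{W08}. What
we need is the bound on the trace, which does not depend on the genus.

\begin{proposition}\label{p:second}
The form $-dd^cu$ is semipositive, and its trace with respect to $\omega$ is at
most $C$.
\end{proposition}

\begin{proof}
The function
\[
G=\tfrac2\pi\big(1-(\tfrac\pi2-|y|)\tan|y|\big)
\]
on $A$ satisfies $0<G\leq C\cos^2y$, and $(2-\Delta)G$ is twice the length
measure of the core geodesic. By Green's formula, the first term of the Hessian
in \eqref{e:Wolf} equals $\int_AG|\mu|^2dA$. Since the Weil-Petersson metric is
K\"ahler, the sum of the Hessians at $\mu$ and $i\mu$ is
$4\,\partial\bar\partial\ell(\mu,\bar\mu)$. With $\xi_j=2\pi j/\ell$, this gives
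\[
\partial\bar\partial\ell(\mu,\bar\mu)
=\frac12\int_AG|\mu|^2dA+\frac\ell4\sum_j\frac{|a_j|^2}{1+\xi_j^2}.
\]
From $(2-\Delta)\cos^2y=4\cos^4y$ we get $\int_AG\cos^4y\,dA=\ell/2$. Hence the
terms involving $a_0$ add up to $\ell|a_0|^2/2=2|\partial\ell(\mu)|^2/\ell$, and
\begin{equation}\label{e:ddu}
-\partial\bar\partial u(\mu,\bar\mu)
=\frac1{2\ell^2}\int_AG|\mu'|^2dA
+\frac1{4\ell}\sum_{j\neq0}\frac{|a_j|^2}{1+\xi_j^2}\ \geq0 .
\end{equation}

Let $\mu_1,\ldots,\mu_n$ be an orthonormal basis, and put
\[
B=\sum_{s=1}^n|\mu_s|^2,\qquad
m(y)=\sum_{s=1}^n\sum_{j\neq0}|a_j(\mu_s)|^2e^{-4\pi jy/\ell}.
\]
The mean of $B$ over the circle at height $y$ is at least $m(y)\cos^4y$. The
value of $B$ at a point is the maximum there of $|\mu|^2$ over unit vectors
$\mu$, so $B\leq C$ on $X_0$ by the mean value inequality.

If $\gamma$ is the core of a tube, let $y_1$ be as in subsection
\ref{ss:geodesics}. Otherwise $\gamma\subset X_0$ and $\ell>\epsilon/2$, and we
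put $y_1=0$. In both cases $\cos y_1$ is comparable to $\ell$, and
$m(\pm y_1)\leq C\ell^{-4}$. Treating positive and negative $j$ separately, we
obtain
\[
m(y)\leq C\ell^{-4}e^{-4\pi(y_1-|y|)/\ell}\qquad\text{for}\quad|y|\leq y_1 .
\]
Since $\cos y\leq\cos y_1+(y_1-|y|)$, it follows that
\begin{equation}\label{e:m}
m(0)\leq C,\qquad
\int_{-y_1}^{y_1}m\cos^2y\,dy\leq\frac C\ell,\qquad
\int_{-y_1}^{y_1}m\cos^4y\,dy\leq C\ell .
\end{equation}
Now sum \eqref{e:ddu} over the basis. The first inequality in \eqref{e:m} bounds
the contribution of the series, and the third bounds that of the integral over
$|y|\leq y_1$. It remains to prove
\begin{equation}\label{e:outside}
\int_{|y|>y_1}GB\,dA\leq C\ell^2 .
\end{equation}

We first observe that the integral of $B$ over any tube in $X$ is at most $C$.
Indeed, expand the $\mu_s$ around the core of that tube. The constant Fourier
modes contribute at most $1$, by Bessel's inequality. The other modes contribute
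at most $C$, by the second inequality in \eqref{e:m} applied to that core.

Let $E$ and $E'$ be the functions on $X$ obtained by summing $G$ and
$G\cdot1_{|y|>y_1}$ over the fibers of $A\to X$. The left hand side of
\eqref{e:outside} is $\int_XE'B\,dA$. We have $E'\leq E$, and $E$ is a positive
solution of $\Delta E=2E$ away from $\gamma$. Inside a tube, $E'=E-G$ if the
core is $\gamma$, and $E'=E$ otherwise. In either case $E'$ is subharmonic
there, so it is at most the maximum of $E$ on the boundary of the tube. By
Harnack's inequality, this maximum is at most $C$ times the integral of $E$ over
the two adjacent strips of width $\frac12$ in $X_0$. These strips are disjoint.
Therefore
\[
\int_XE'B\,dA\leq C\int_{X_0}E\,dA\leq C\int_{|y|>y_1}G\,dA
\leq C\ell\,(\tfrac\pi2-y_1)\leq C\ell^2 . \qedhere
\]
\end{proof}

\section{Exponential moments of the function $N$}\label{s:moments}

\begin{proposition}\label{p:moments}
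We have $N\leq Cg$ on $\M_g$. For every $s>0$, the expectation $\E(e^{sN})$ is
bounded independently of $g$.
\end{proposition}

\begin{proof}
Choose a maximal family of disjoint short geodesics, and let $r\leq3g-3$ be its
size. Every other short geodesic crosses a member of the family. A member which
is crossed lies in $X_0$, and the short geodesics crossing it are homotopic to
loops of length at most $2L$ based at a fixed one of its points. By comparing
areas in the universal cover, there are at most $C$ classes of such loops. Hence
$N\leq Cr$.

Let $M_k$ be the number of sets of $k$ disjoint short geodesics. Since
$M_k\geq\binom rk$, we have $e^{sN}\leq\sum_ke^{Csk}M_k$. It is therefore enough
to show
\begin{equation}\label{e:Mk}
\E(M_k)\leq C^kk^{-k/3}\qquad\text{for}\quad 1\leq k\leq3g-3 .
\end{equation}

Put $W_\chi=(4\pi^2)^\chi(\chi-1)!\,\chi^{-1/2}$. By \eqref{e:Mirz} and
\eqref{e:MZ}, $V_g$ is comparable to $W_{2g-2}$, and
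$V_{h,m}\leq C^mW_{2h-2+m}$ for $m\geq1$. From here on let $\chi=2g-2$.
Mirzakhani's integration formula \cite{M07}, together with \eqref{e:Mirz}, gives
\[
\E(M_k)\leq\frac{C^k}{W_\chi}\sum_\Gamma
\frac1{|\operatorname{Aut}\Gamma|}\prod_{v}W_{\chi_v}.
\]
Here $\Gamma$ runs over the stable graphs of genus $g$ with $k$ edges, and
$\chi_v=2g_v-2+n_v$ for a vertex $v$ of genus $g_v$ and valence $n_v$.

Suppose that $\Gamma$ has $p\leq k+1$ vertices. Labeling the vertices and the
oriented edges replaces the weight $1/|\operatorname{Aut}\Gamma|$ by
$1/(2^kk!\,p!)$. There are fewer than $4^k$ sequences $(n_1,\ldots,n_p)$ with
sum $2k$. For each of them there are $(2k)!/\prod n_v!$ ways to attach the
half-edges. We fix such a sequence and sum over the $\chi_v$.

Put $c_v=\max(n_v-3,0)$ and $c=\sum c_v$. Then $\chi_v-1=c_v+d_v$, where
$d_v\geq0$ and $d=\sum d_v=\chi-p-c$. Multinomial coefficients are
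supermultiplicative, so
\[
\frac{\prod(\chi_v-1)!}{(\chi-p)!}\leq
\frac{\prod c_v!}{c!}\cdot\frac{\prod d_v!}{d!}.
\]
The sum of the last factor over all $(d_v)$ is at most $3^p$, by repeated use of
$\sum_j\binom dj^{-1}\leq3$. We also have $\prod\chi_v\geq\chi/p$, and
\[
\frac{(\chi-1)!}{(\chi-p)!}\geq\Big(\frac{\chi-1}e\Big)^{p-1}
\geq\Big(\frac k{3e}\Big)^{p-1}.
\]
Hence the contribution of the fixed sequence to $\E(M_k)$ is at most
\[
C^k\,\frac{(2k)!}{k!\,p!\,c!\,k^p}\leq C^kk^{\,k-2p-c},
\]
where we used $c_v\leq n_v$ and $j!\geq k^je^{-k}$. Finally
$3p+c\geq\sum n_v=2k$, so $2p+c\geq4k/3$. This proves \eqref{e:Mk}.
\end{proof}

\section{Definition of the metric on $D$}\label{s:metric}

\subsection{The potential $\Psi$}

Let $D$ be as in Theorem \ref{t:main}. Fix $L_0>2\pi\sqrt t$ and
$L>\max(L_0,2\pi\sqrt T)$. We can choose smooth functions $p_0$ and $p$ with
values in $[0,1)$, compactly supported in $(0,L_0)$ and $(0,L)$ respectively,
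such that
\[
\int_0^\infty2x\,p_0(x)\,dx=4\pi^2t,\qquad
\int_0^\infty2x\,p(x)\,dx=4\pi^2T .
\]
For $i\geq1$ put $p_i=(t_i/T)\,p$. All the $p_i$ are bounded by one number
$\sigma<1$, which does not depend on $g$. Define $h_i$ by
\[
h_i(u)=0\quad\text{for}\quad u\leq1/L,\qquad
h_i''(u)=-2u^{-3}p_i(1/u).
\]
Then $-4\pi^2t_i\leq h_i'\leq0$, and $h_i'=-4\pi^2t_i$ for large $u$. We set
\[
\Psi=\sum_i\ \sum_{\gamma\text{ of type }i}h_i(1/\ell_\gamma),\qquad
\Theta=\omega+dd^c\Psi .
\]
Only short geodesics contribute, so $\Psi$ is a smooth function on $\M_g$. By
\eqref{e:pinch}, the weights
\[
\rho+\Psi-\sum_jt_{i(j)}\log|q_j|^2
\]
are locally bounded on $\Mb_g$. They define a metric on $D$, whose curvature
over $\M_g$ is $\Theta$.

\begin{proposition}\label{p:curvature}
On $\M_g$ we have $\Theta\geq-CN\omega$ and $|\Theta^n|\leq e^{CN}\omega^n$.
There is a radius $R$, independent of $g$, such that $\Theta>0$ on
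$\mathcal{G}(L,R)$.
\end{proposition}

\begin{proof}
Let $u_\gamma=1/\ell_\gamma$, and write $h_\gamma=h_i$ and $p_\gamma=p_i$ for
$\gamma$ of type $i$. Then $\Theta=\omega+\alpha-\beta$, where
\[
\alpha=\sum_\gamma h_\gamma'(u_\gamma)\,dd^cu_\gamma,\qquad
\beta=\sum_\gamma2\ell_\gamma^3\,p_\gamma(\ell_\gamma)\,
\frac i{2\pi}\,\partial u_\gamma\wedge\bar\partial u_\gamma .
\]
By Proposition \ref{p:second}, $\alpha\geq0$ and $\tr_\omega\alpha\leq CN$. If
we identify $\omega$ with the Hermitian form $\|\mu\|^2$, then by
\eqref{e:omega} the form $\beta$ becomes
\[
\sum_\gamma p_\gamma(\ell_\gamma)\cdot
2\pi\ell_\gamma^3\,|\partial u_\gamma(\mu)|^2 .
\]
Each term has rank at most one. So Lemma \ref{l:first}, applied to the standard
collars, gives $\tr_\omega\beta\leq CN$. The first two claims follow, since
$|\Theta^n|\leq\exp(\tr_\omega\alpha+\tr_\omega\beta)\,\omega^n$.

On $\mathcal{G}(L,R)$ we apply Lemma \ref{l:first} to the disjoint collars of
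radius $R$, and obtain $\beta\leq\sigma\theta^{-1}\omega$. For large $R$ we have
$\theta>\sigma$, and hence $\Theta>0$.
\end{proof}

\subsection{Holomorphic Morse inequalities}

Let $\M(j)\subset\M_g$ be the set where $\Theta$ is nondegenerate with exactly
$j$ negative eigenvalues. For a smooth metric on a compact manifold, the
inequalities below are those of Demailly \cite{De}. Our metric is only known to
be bounded at the boundary, so an approximation is needed.

\begin{proposition}\label{p:Morse}
We have $D^n=\int_{\M_g}\Theta^n$, and
\[
\int_{\M(0)\cup\M(1)}\Theta^n\ \leq\ \vol(D)\ \leq\ \int_{\M(0)}\Theta^n .
\]
\end{proposition}

\begin{proof}
Pull everything back by a generically finite surjective morphism $Y\to\Mb_g$
from a projective manifold. This multiplies all the terms by the degree. Let
$\Sigma\subset Y$ be the preimage of the boundary.

The genus is fixed here, so by Propositions \ref{p:moments} and
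\ref{p:curvature} there is an integer $a>0$ with $\Theta+a\omega\geq0$. The
forms $\Theta_1=\Theta+a\omega$ and $\Theta_2=a\omega$ extend across $\Sigma$ as
positive currents with bounded potentials. Write
$\Theta_j=\vartheta_j+dd^c\psi_j$, where $\vartheta_j$ is the curvature of a
smooth metric. Choose a K\"ahler form $\omega_Y$ such that
$\vartheta_j+\frac12\omega_Y>0$ for $j=1,2$.

Let $U$ be an open neighborhood of $\Sigma$. Take a smooth function $\zeta$ equal
to $1$ near $\Sigma$ and to $-1$ outside $U$, and take $\eta>0$ with
$\eta\,dd^c\zeta\geq-\frac12\omega_Y$. By Demailly's regularization theorem (see
\cite{BK}), $\psi_j$ is a decreasing limit of smooth
$(\vartheta_j+\frac12\omega_Y)$-plurisubharmonic functions. By Dini's theorem
one of them, say $\psi_j'$, is less than $\psi_j+\eta/2$ outside $U$. A
regularized maximum $\tilde\psi_j$ of $\psi_j$ and $\psi_j'+\eta\zeta$ then
agrees with the first function outside $U$, and with the second near $\Sigma$.
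So it is smooth on $Y$, and
$\tilde\Theta_j=\vartheta_j+dd^c\tilde\psi_j\geq-\omega_Y$.

The form $\tilde\Theta=\tilde\Theta_1-\tilde\Theta_2$ is the curvature of a
smooth metric on $D$, so the assertions hold for $\tilde\Theta$ on $Y$. It
coincides with $\Theta$ outside $U$, and
\[
\int_U|\tilde\Theta^n|
\leq\int_U(\tilde\Theta_1+\tilde\Theta_2+2\omega_Y)^n
=\int_{U\setminus\Sigma}(\Theta_1+\Theta_2+2\omega_Y)^n .
\]
For the equality we used that the Monge-Amp\`ere measure of a positive current
with bounded potentials does not charge $\Sigma$, and has total mass determined
by the cohomology class \cite{BT}. The last integral also bounds
$\int_{U\setminus\Sigma}|\Theta^n|$, and it tends to zero as $U$ shrinks to
$\Sigma$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Take $L_0$, $L$, $\Theta$ and $\mathcal{G}=\mathcal{G}(L,R)$ as in Section
\ref{s:metric}. By Proposition \ref{p:curvature} and the Cauchy-Schwarz
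inequality,
\[
\frac1{\kappa^n}\int_{\M_g\setminus\mathcal{G}}|\Theta^n|
\leq\big(1-\P(\mathcal{G})\big)^{1/2}\,\E\big(e^{2CN}\big)^{1/2}.
\]
This tends to zero as $g\to\infty$, by \eqref{e:random} and Proposition
\ref{p:moments}. Since $\mathcal{G}\subset\M(0)$, Proposition \ref{p:Morse} gives
\begin{equation}\label{e:both}
\vol(D)=\int_{\mathcal{G}}\Theta^n+o(\kappa^n),\qquad
D^n=\int_{\mathcal{G}}\Theta^n+o(\kappa^n),
\end{equation}
uniformly in the $t_i$.

The integrand is positive on $\mathcal{G}$. A surface in $\mathcal{G}$ has no
short separating geodesic, so if its systole is at least $L_0$, then
$\Theta=\omega$ there. By \eqref{e:random},
\[
\liminf_{g\to\infty}\frac{\vol(D)}{\kappa^n}\geq e^{-\Lambda(L_0)},
\]
and we may let $L_0$ decrease to $2\pi\sqrt t$.

In the other direction, every surface in $\mathcal{S}_D\cap\mathcal{G}$ has
systole at least $2\pi\sqrt t$. So Theorem \ref{t:upper} and \eqref{e:random} give
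\begin{equation}\label{e:limsup}
\limsup_{g\to\infty}\frac{\vol(D)}{\kappa^n}
\leq\limsup_{g\to\infty}\P(\mathcal{S}_D)
\leq e^{-\Lambda(2\pi\sqrt t)} .
\end{equation}
Together with \eqref{e:both}, these two bounds establish Theorem \ref{t:main}.

Corollary \ref{c:canonical} is the case $t=\frac{11}{13}$, $T=\frac{23}{13}$, by
\eqref{e:K} and the homogeneity of the volume. For Corollary \ref{c:bergman},
equation \eqref{e:positive-part} shows that
\[
\lim_{k\to\infty}\big\|\,\nu_k-\P|_{\mathcal{S}_D}\big\|
=\P(\mathcal{S}_D)-\frac{\vol(D)}{\kappa^n}.
\]
The right hand side tends to zero as $g\to\infty$, by Theorem \ref{t:main} and
\eqref{e:limsup}.

\end{document}
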